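\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lim}{Lim}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\tr}{\tilde\rho}
\newcommand{\tP}{\tilde\Phi}
\newcommand{\at}{\mathrm{at}}
\newcommand{\eps}{\varepsilon}

\keywords{Fixed point property, nonexpansive mappings, variable Lebesgue spaces, Musielak--Orlicz spaces, asymptotically isometric copies of $\ell_1$, renorming.}

\begin{document}

\title[Fixed point properties in Musielak--Orlicz spaces]{Fixed point properties in Musielak--Orlicz spaces and their subspaces}
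\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the fixed point property (FPP) and the weak fixed point property ($w$-FPP) for all Musielak--Orlicz spaces over a $\sigma$-finite measure, endowed with the Luxemburg norm. Such a space has the FPP if and only if it contains no asymptotically isometric copy of $\ell_1$, and it has the $w$-FPP if and only if it contains no isometric copy of $L^1[0,1]$. The first equivalence holds for every closed subspace precisely when the norm is order continuous. In particular, we determine all the closed subspaces of an order continuous variable Lebesgue space which have the FPP. As further consequences, every separable Orlicz space on $[0,1]$ generated by a nonlinear function has the FPP, and $L^1[0,1]$ has an equivalent rearrangement invariant norm with the FPP.
\end{abstract}

\maketitle

\section{Introduction}

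Musielak--Orlicz spaces $L^\Phi$ are obtained from the Lebesgue spaces by replacing $|u|^p$ with a convex function $\Phi(t,u)$ which may change from point to point \cite{Mu}. The choice $\Phi(t,u)=|u|^{p(t)}$ gives the variable Lebesgue spaces $L^{p(\cdot)}(\Omega)$, and functions independent of $t$ give the Orlicz spaces. In this paper all these spaces carry the Luxemburg norm.

\medskip

A Banach space has the fixed point property (FPP) if every nonexpansive self-mapping of a nonempty closed bounded convex subset has a fixed point. It has the weak fixed point property ($w$-FPP) if this is so for weakly compact convex subsets. Alspach \cite{Al} showed that $L^1[0,1]$ fails the $w$-FPP, while Maurey \cite{Ma} proved that its reflexive subspaces have the FPP. Dowling and Lennard \cite{DL} proved that every other closed subspace contains an asymptotically isometric copy (a.i.c.) of $\ell_1$, and that such a copy rules out the FPP. A recent preprint \cite{OA}, which we do not use, establishes the FPP for all reflexive spaces. Much less is known without reflexivity. The first nonreflexive space with the FPP was Lin's renorming of $\ell_1$ \cite{Lin}; see \cite{HJ,nic} for later examples.

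Dom\'{\i}nguez Benavides and Jap\'on \cite{DJ} proved that $L^{p(\cdot)}(\Omega)$ has the $w$-FPP exactly when it contains no isometric copy of $L^1[0,1]$. For bounded exponents they also proved that reflexive subspaces have the FPP, and they found that some nonreflexive subspaces have it as well. They asked whether $L^{p(\cdot)}(\Omega)$ has the FPP whenever it contains no isometric copy of $\ell_1$. This was answered affirmatively by Dom\'{\i}nguez Benavides, Jap\'on and Lin \cite{DJL}, which is the work closest to ours. Their method uses a family of projections with uniform convexity properties, along which the norm behaves asymptotically like that of $\ell_1$. We assume no structure of this kind, and we treat arbitrary functions $\Phi$ and arbitrary closed subspaces.

\medskip

The article is organized as follows.

\medskip

In the second section we collect the facts on $L^\Phi$ that we need. The main one is that an order continuous $L^\Phi$ is stable in the sense of Krivine and Maurey \cite{KM}. For Orlicz spaces this is due to Garling \cite{Ga}.

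\medskip

The third section reduces the fixed point problem to equi-integrable domains. We minimize the asymptotic radius over approximate fixed points and then perturb a nearly minimal configuration. This strategy comes from \cite{Lin}, and the role of the derivative at the origin was isolated in \cite{nic}. Here stability allows us to perturb both members of a nearly minimal pair, and an elementary inequality shows that one of the two perturbations gains. No smoothness or strict convexity is required.

\medskip

In the fourth section we study minimal invariant sets, following Maurey's ideas \cite{Ma} and the pointwise argument of \cite[Lemma 3.2]{DJ}. We prove that {\it a Musielak--Orlicz space has the $w$-FPP if and only if it contains no isometric copy of $L^1[0,1]$} (Theorem \ref{weak}). This extends \cite[Theorem 3.3]{DJ}, as far as the $w$-FPP is concerned, to every $\Phi$. For purely atomic measures, see also \cite[Section 6]{c0}.

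\medskip

The fifth section contains the main result: {\it a closed subspace of an order continuous Musielak--Orlicz space has the FPP if and only if it contains no a.i.c.\ of $\ell_1$} (Theorem \ref{main}). Order continuity is necessary for this statement. For the whole space the equivalence holds with no hypothesis at all (Corollary \ref{whole}).

\medskip

In the last section we make the criterion explicit. For variable Lebesgue spaces it contains the theorem of Maurey, Dowling and Lennard, its partial extension in \cite{DJ}, and the characterization in \cite{DJL}. For Orlicz spaces it shows, for instance, that $L\log L$ has the FPP. This contrasts with the Orlicz norm, for which the FPP is equivalent to reflexivity \cite{DLT,TC}. Finally, we obtain an equivalent norm with the FPP on $L^1[0,1]$. As far as we know, the existence of such a norm was an open problem; certain subspaces were renormed in \cite{HJ}.

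\section{Preliminaries and stability in Musielak--Orlicz spaces}

All spaces are real. We fix a $\sigma$-finite measure space $(\Omega,\Sigma,\mu)$, with nonatomic part $\Omega_c$, and a probability $P$ equivalent to $\mu$. Convergence in measure always refers to $P$.

\begin{definition}
Let $\Phi:\Omega\times\mathbb R\to[0,\infty]$ be measurable in the first variable. Assume that each $\Phi(t,\cdot)$ is even, convex, lower semicontinuous, zero at $0$, finite near $0$ and not identically zero. In order to include the exponent $p=\infty$, we allow an exceptional finite set $A$ of atoms, possibly empty, on which $\Phi\equiv0$. Put
$$
\rho(f)=\int_\Omega\Phi(t,f(t))\,d\mu+q(f),\qquad q(f)=\max_{a\in A}|f(a)|,
$$
with $q=0$ if $A=\emptyset$. The Musielak--Orlicz space $L^\Phi$ consists of the measurable functions $f$ for which $\|f\|=\inf\{r>0:\rho(f/r)\le1\}$ is finite.
\end{definition}

We use the following standard facts. The space $L^\Phi$ is a Banach function lattice with the Fatou property, and it contains a function $e>0$. We have $\|f\|\le\max\{1,\rho(f)\}$, and $\rho(f)\le\|f\|$ if $\|f\|\le1$. Bounded sets are bounded in measure, that is, $P(|f|>ke)\to0$ uniformly on them as $k\to\infty$.

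The norm is order continuous if $\|f\chi_E\|\to0$ as $P(E)\to0$, for every $f\in L^\Phi$. In that case functionals are given by integration and order intervals are weakly compact \cite{MN}.

\begin{definition}\label{singular}
Let $\alpha(t)=\lim_{u\to0^+}\Phi(t,u)/u$ and $N(f)=\int_\Omega\alpha|f|\,d\mu$. A sequence $(f_n)$ in the unit ball of $L^\Phi$ is {\it singular} if $\alpha f_n\to0$ in measure and $N(f_n)\to1$.
\end{definition}

The seminorm $N$ satisfies $N\le\rho$, and hence $N(f)\le\|f\|$. The first part of the next lemma is well known (see \cite{Hu}).

\begin{lem}\label{oc}
If the norm is not order continuous, then $L^\Phi$ contains $\ell_\infty$ isometrically. If it is order continuous, then for every $\eps>0$ there is $\gamma>0$ such that
\begin{equation}\label{OC}
\rho(f)\le\gamma\ \text{ and }\ P(\supp f)\le\gamma\quad\Longrightarrow\quad\|f\|\le\eps .
\end{equation}
\end{lem}

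\begin{proof}
In the first case there are $f$ and $E_n\downarrow\emptyset$ with $\|f\chi_{E_n}\|\downarrow1$. For $r>1$, dominated convergence gives $\rho(f\chi_{E_n}/r)\to0$. By the Fatou property we can choose disjoint functions $g_k=\frac{k}{k+1}f\chi_{E_{n_k}\setminus E_{n_{k+1}}}$ with $\rho(g_k)\le2^{-k}$ and $\|g_k\|\to1$. Split $\mathbb N$ into infinitely many infinite sets $I_i$ and put $u_i=\sum_{k\in I_i}g_k$. Then $\|u_i\|\ge1$ and $\rho(\sum_iu_i)\le1$. Hence $(c_i)\mapsto\sum_i c_iu_i$ is an isometry on $\ell_\infty$.

If \eqref{OC} fails for some $\eps$, take $f_n$ with $\|f_n\|>\eps$ such that $\rho(f_n)$ and $P(\supp f_n)$ are at most $2^{-n}$. Then $f=\sup_n|f_n|$ satisfies $\rho(f)\le1$ and $\|f\chi_{\supp f_n}\|>\eps$. So the norm is not order continuous.
\end{proof}

{\it From now on, until Theorem \ref{weak}, the norm is assumed to be order continuous.}

\medskip

For an atom $a$ we write $f[a]=f(a)\|\chi_a\|$, and we put $\|f\|_\at=\sup_a|f[a]|$. Then $\|f\|_\at\le\|f\|$, and $(f[a])_a\in c_0$ by order continuity.

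On atoms, $\Phi$ may be very steep or even infinite, so we truncate its slope. Let $L\ge2$, and let $\Phi'$ be the right derivative of $\Phi$ in $u$, with value $\infty$ from the end of the domain of finiteness on. For an atom $a\notin A$ put
$$
\Phi_L(a,u)=\int_0^{|u|}\min\Big\{\Phi'(a,v),\frac{L\|\chi_a\|}{\mu(a)}\Big\}\,dv ,
$$
and put $\Phi_L=\Phi$ elsewhere. Let $\rho_L$ and $\|\cdot\|_L$ be the corresponding modular (including $q$) and norm. Then $\rho=\rho_L+\sigma_L$, where $\sigma_L(f)$ is a sum over the atoms of convex nondecreasing functions of $|f[a]|$.

\begin{lem}\label{trunc}
\begin{itemize}
\item[$a)$] The term of $\sigma_L(f)$ corresponding to $a$ vanishes if $|f[a]|\le1-1/L$.
\item[$b)$] $\frac{L-1}{L+1}\|f\|\le\|f\|_L\le\|f\|$ for all $f\in L^\Phi$.
\item[$c)$] $\rho_L$ is bounded and Lipschitz on bounded sets. In particular, $\Phi_L(t,\cdot)$ is finite for almost every $t$.
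\end{itemize}
\end{lem}

\begin{proof}
Let $a\notin A$ be an atom and $b=1/\|\chi_a\|$. Then $\Phi(a,b)\mu(a)\le1$ and $\Phi(a,v)\mu(a)>1$ for $v>b$. By convexity, $\Phi'(a,v)\le L/(b\mu(a))$ for $v\le(1-1/L)b$. This proves $a)$.

Either $\Phi_L(a,\cdot)=\Phi(a,\cdot)$ on $[0,v]$ for some $v>b$, or $\Phi_L(a,\cdot)$ has slope $L/(b\mu(a))$ beyond $b$. In both cases $\Phi_L(a,u)\mu(a)>1$ for $u>(1+1/L)b$. Thus $\rho_L(f)\le1$ implies $\|f\|_\at\le1+1/L$. By $a)$, it then implies $\rho(\frac{L-1}{L+1}f)\le1$. This proves $b)$.

For $c)$, let $\|f\|\le1$ and $R\ge1$, and take $\gamma$ from \eqref{OC} for $\eps=1/R$. The measure $dP+\Phi(t,f)\,d\mu$ has mass at most $2$. So $\Omega$ splits into a number of pieces bounded independently of $f$, each of which is an atom, or else is disjoint from $A$ and has mass at most $\gamma$. An atom contributes at most $LR$ to $\rho_L(Rf)$. Any other piece contributes at most $1$, by \eqref{OC}. Hence $\rho_L$ is bounded on bounded sets, and being convex it is Lipschitz on them. The last assertion follows by considering the multiples of $e$.
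\end{proof}

We write $\tP$, $\tr$ and $\sigma$ for $\Phi_4$, $\rho_4$ and $\sigma_4$, and we put
$$
\Psi(t,u)=\tP(t,u)-\alpha(t)|u|,\qquad\psi(f)=\int_\Omega\Psi(t,f(t))\,d\mu .
$$
The function $\Psi(t,\cdot)$ is even, convex and nonnegative, and $\psi$ is Lipschitz on bounded sets. Moreover
\begin{equation}\label{dec}
\rho=\tr+\sigma,\qquad\tr=N+\psi+q,\qquad\sigma(f)=0\ \text{ if }\|f\|_\at\le3/4 .
\end{equation}

For a bounded set $S\subset L^\Phi$ define
$$
\omega(S)=\inf_{\gamma>0}\ \sup\{\|f\chi_E\|:f\in S,\ P(E)\le\gamma\}.
$$
We call $S$ equi-integrable if $\omega(S)=0$. Such a set is uniformly approximated by the order intervals $[-ke,ke]$, and so it is relatively weakly compact.

\begin{lem}\label{split}
Every bounded sequence in $L^\Phi$ has a subsequence of the form $x_n=g_n+h_n$, where $(g_n)$ is equi-integrable and $h_n=x_n\chi_{E_n}$ for some pairwise disjoint sets $E_n$.
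\end{lem}

\begin{proof}
For $L^1(P)$ this is the classical subsequence splitting lemma \cite[Section 5.2]{AK}. In general, assume $\|x_n\|\le1$, apply that case to $\Phi(t,x_n)\,d\mu/dP$, and use \eqref{OC}.
\end{proof}

\begin{lem}\label{stable}
Let $\cU,\cV$ be ultrafilters on bounded subsets of $L^\Phi$. If $G=\rho_L$ or $G=\|\cdot\|$, then
$$
\lim_{x\to\cU}\lim_{y\to\cV}G(x-y)=\lim_{y\to\cV}\lim_{x\to\cU}G(x-y).
$$
\end{lem}

\begin{proof}
Let $G=\rho_L$. If the two limits differed, the usual inductive selection would give bounded sequences $(x_n)$, $(y_m)$ whose two iterated limits exist and differ. Passing to subsequences, write $x_n=g_n+h_n$ and $y_m=g'_m+h'_m$ as in Lemma \ref{split}. The limits below are taken along a free ultrafilter on $\mathbb N$.

If $S$ is equi-integrable, then $\|g\chi_{E_n}\|\to0$ uniformly for $g\in S$. By Lemma \ref{trunc}.$c)$,
$$
\sup_{g\in S}|\rho_L(g\pm h_n)-\rho_L(g)-\rho_L(h_n)|\to0,
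$$
and the same holds for $(h'_m)$. Hence each iterated limit of $\rho_L(x_n-y_m)$ equals $\lim_n\rho_L(h_n)+\lim_m\rho_L(h'_m)$ plus the corresponding iterated limit of $\rho_L(g_n-g'_m)$.

Up to an arbitrarily small uniform error in norm, $g_n=\sum_ir_ie\chi_{D_{n,i}}$ and $g'_m=\sum_jr_je\chi_{D'_{m,j}}$. Here $\{r_i\}$ is a fixed finite set of scalars, and $(D_{n,i})_i$, $(D'_{m,j})_j$ are partitions of $\Omega$. For such functions
$$
\rho_L(g_n-g'_m)=\sum_{i,j}\int_\Omega\chi_{D_{n,i}}\chi_{D'_{m,j}}\,\Phi_L(t,(r_i-r_j)e)\,d\mu+q(g_n-g'_m).
$$
Each integral is an inner product of two bounded sequences in a Hilbert space, and $q$ depends on finitely many coordinates. So the iterated limits agree, a contradiction.

By Lemma \ref{trunc}.$c)$, an iterated limit of $\|x-y\|_L$ is at most $r>0$ if and only if the same iterated limit of $\rho_L((x-y)/r)$ is at most $1$. Thus the statement holds for $\|\cdot\|_L$. Now let $L\to\infty$ and use Lemma \ref{trunc}.$b)$.
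\end{proof}

\section{Equi-integrable invariant sets}

In this section $X$ is a closed subspace of $L^\Phi$, the set $C\subset X$ is nonempty, closed, bounded and convex, and $T:C\to C$ is nonexpansive and has no fixed point. An {\it invariant set} is a nonempty closed convex set $K\subset C$ with $T(K)\subset K$. Every invariant set contains an approximate fixed point sequence (a.f.p.s.), that is, a sequence with $\|x_n-Tx_n\|\to0$.

Let $\cA(K)$ be the set of ultrafilters $\cU$ on $C$ such that $K\in\cU$ and $\lim_{x\to\cU}\|x-Tx\|=0$. Put
$$
r_\cU(z)=\lim_{x\to\cU}\|x-z\|,\qquad d(\cU,\cV)=\lim_{y\to\cV}r_\cU(y),
$$
$$
\delta(K)=\inf\{r_\cU(z):\cU\in\cA(K),\ z\in K\}.
$$
For $\cU\in\cA(K)$, every nonempty set of the form $\{z\in K:r_\cU(z)\le r\}$ is invariant. The number $\delta(K)$ does not decrease when $K$ shrinks. By Lemma \ref{stable}, $d$ is symmetric.

We fix a free ultrafilter on $\mathbb N$. Given $\cU_j\in\cA(K)$, their limit $\lim_j\cU_j$ along it is the ultrafilter whose limit operation is $\lim_j\lim_{x\to\cU_j}$. It again belongs to $\cA(K)$.

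The first lemma is Maurey's metric convexity of approximate fixed points \cite{Ma}.

\begin{lem}\label{between}
Let $K$ be invariant, $x,y\in K$ and $0<\theta<1$. Assume that $\beta=\max\{\|x-Tx\|,\|y-Ty\|\}^{1/2}<1$. Then there is $w\in K$ with $\|w-Tw\|\le\beta\diam K$ and
$$
\|w-x\|\le\theta\|x-y\|+\beta,\qquad\|w-y\|\le(1-\theta)\|x-y\|+\beta .
$$
\end{lem}

\begin{proof}
Let $w$ be the fixed point of the contraction $w\mapsto(1-\beta)Tw+\beta((1-\theta)x+\theta y)$ on $K$. The bound for $\|w-Tw\|$ is clear. Also $\|w-x\|\le(1-\beta)(\|w-x\|+\beta^2)+\beta\theta\|x-y\|$, which gives the bound for $\|w-x\|$. The last bound is analogous.
\end{proof}

For $0<\lambda<1$ consider the convexity defect
$$
\Delta_\lambda(f,g)=(1-\lambda)\tr(f)+\lambda\tr(g)-\tr((1-\lambda)f+\lambda g).
$$
The next lemma says that this defect is small at nearly minimal configurations. When $\sigma=0$, it follows quickly from $r_\cU((1-\lambda)y+\lambda z)\ge\delta(K)$. The work in the proof is needed only for atoms on which $\Phi$ is steep.

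\begin{lem}\label{defect}
Let $K$ be invariant with $\delta(K)=1$ and $\diam K\le R$. Let $\cU,\cV\in\cA(K)$, $z\in K$ and $\eps,\eta\ge0$ satisfy $d(\cU,\cV)\le1+\eps$ and $r_\cU(z)\le1+\eta$. Then, for $0<\lambda\le1/4$,
$$
\lim_{y\to\cV}\lim_{x\to\cU}\Delta_\lambda(x-y,x-z)\le M(\eps+\lambda\eta),
$$
where $M$ depends only on $R$ and on the space $L^\Phi$.
\end{lem}

\begin{proof}
We may assume $\eta\le R$. Fix $s>\eps+\lambda\eta$. It suffices to show that the limit is $O(s)$, where implied constants depend only on $R$ and on the space. Since $\Delta_\lambda$ is bounded on bounded sets, we may assume $s\le1/100$. Put $\tau=s/8$ and $\kappa=54s$. The phrase ``for most $(x,y)$'' refers to the ultrafilter on $K\times K$ given by the iterated limit.

\medskip

Step 1: Choice of a center. Let $\bar x$ and $\bar y$ be the functions given on each atom by the limits of $x$ along $\cU$ and of $y$ along $\cV$, and equal to zero on $\Omega_c$. They belong to $L^\Phi$ by the Fatou property. Therefore $(x[a])_a\to(\bar x[a])_a$ and $(y[a])_a\to(\bar y[a])_a$ weakly in $c_0$. Put
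$$
Q=\lim_{y\to\cV}\lim_{x\to\cU}\tr(x-(1-\lambda)y-\lambda z).
$$
The set of those $y\in K$ for which the inner limit is at most $Q+s$ is convex and belongs to $\cV$. By Mazur's theorem there are $y'$ in this set and $x'\in K$ with $\|y'-\bar y\|_\at\le\tau$ and $\|x'-\bar x\|_\at\le\tau$. Put $c=(1-\kappa)y'+\kappa x'\in K$.

\medskip

Step 2: A comparison on the atoms. Let $w=w(x,y)$ be given by Lemma \ref{between} with $\theta=8s$. For most $(x,y)$ we have $\|x-y\|\le1+s$ and $\|x-z\|\le1+\eta+s$, and $\beta$ is as small as we wish. Hence, for most $(x,y)$,
$$
\|w-x\|\le9s,\qquad\|w-y\|\le r_0:=1-7s,\qquad\|w-z\|\le r_2:=1+\eta+10s .
$$
We claim that, for most $(x,y)$ and every atom $a$,
\begin{equation}\label{atoms}
|(w-c)[a]|\le\max\{1/2,\ |(w-y)[a]|+4\tau\}.
\end{equation}
Choose a finite set $G$ of atoms outside which $|\bar x[a]|,|\bar y[a]|\le\tau$. For most $(x,y)$ we have $|(x-\bar x)[a]|,|(y-\bar y)[a]|\le\tau$ for all $a\in G$, and $\min\{|x[a]|,|y[a]|\}\le2\tau$ for all $a\notin G$. The latter holds because, for fixed $y$, only finitely many atoms satisfy $|y[a]|>2\tau$.

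If $a\in G$, then
$$
|(w-c)[a]|\le(1-\kappa)|(x-y)[a]|+9s+2\tau .
$$
When $|(x-y)[a]|\le1/3$, this is at most $1/2$. Otherwise it is at most $|(w-y)[a]|+18s-\kappa/3+2\tau=|(w-y)[a]|+2\tau$.

If $a\notin G$, then $|c[a]|\le2\tau$. When $|x[a]|\le2\tau$, we get $|(w-c)[a]|\le9s+4\tau\le1/2$. When $|y[a]|\le2\tau$, we get $|(w-c)[a]|\le|(w-y)[a]|+4\tau$. This proves \eqref{atoms}.

Put $r_1=1-6s$, so that $r_0/r_1\le1-8\tau$. By \eqref{atoms}, for each atom either $|(w-c)[a]|/r_1\le3/4$ or $|(w-c)[a]|/r_1\le|(w-y)[a]|/r_0$. Lemma \ref{trunc}.$a)$ now gives
\begin{equation}\label{steep}
\sigma\Big(\frac{w-c}{r_1}\Big)\le\sigma\Big(\frac{w-y}{r_0}\Big)\le1-\tr\Big(\frac{w-y}{r_0}\Big).
\end{equation}

\medskip

Step 3: Use of minimality. Put
$$
v=w-(1-\lambda)c-\lambda z,\qquad r=(1-\lambda)r_1+\lambda r_2,\qquad\lambda'=\lambda r_2/r .
$$
Then $1-6s\le r\le1-s$ and $\lambda'=\lambda+O(s)$, and
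$$
\frac vr=(1-\lambda')\frac{w-c}{r_1}+\lambda'\frac{w-z}{r_2}.
$$
We use the convexity of $\sigma$, inequality \eqref{steep}, the bound $\rho((w-z)/r_2)\le1$, the Lipschitz property of $\tr$, and $\lambda\eta\le s$. For most $(x,y)$ they give
\begin{align*}
\sigma(v/r)&\le1-(1-\lambda')\tr\Big(\frac{w-y}{r_0}\Big)-\lambda'\tr\Big(\frac{w-z}{r_2}\Big)\\
&\le1-(1-\lambda)\tr(x-y)-\lambda\tr(x-z)+O(s),\\
\tr(v/r)&\le\tr(x-(1-\lambda)y'-\lambda z)+O(s)\le Q+O(s).
\end{align*}
The image of our ultrafilter under $w$ belongs to $\cA(K)$, and $(1-\lambda)c+\lambda z$ is an element of $K$ independent of $(x,y)$. Hence $\lim\|v\|\ge\delta(K)=1>r$, and so $\rho(v/r)>1$ for most $(x,y)$. Adding the two estimates and passing to the limit completes the proof.
\end{proof}

The following inequality bounds the sum of two defects from below.

\begin{lem}\label{scalar}
Let $\varphi:\mathbb R\to[0,\infty)$ be even and convex with $\varphi(0)=0$, and let $0<\lambda<1$. Put $\Delta^\varphi(u,v)=(1-\lambda)\varphi(u)+\lambda\varphi(v)-\varphi((1-\lambda)u+\lambda v)$. If $x,y,z\in\mathbb R$ and $D$ is the distance from $z$ to the segment with endpoints $x$ and $y$, then
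$$
\Delta^\varphi(x-y,x-z)+\Delta^\varphi(y-x,y-z)\ge\lambda\varphi(D)-\varphi(\lambda D).
$$
\end{lem}

\begin{proof}
Both defects are nonnegative, so we may assume $D>0$. By symmetry we may assume that $y$ lies between $x$ and $z$. Then $|y-z|=D$ and $(y-x)(y-z)\le0$. Hence
\begin{align*}
\varphi((1-\lambda)(y-x)+\lambda(y-z))&\le\max\{\varphi((1-\lambda)(y-x)),\varphi(\lambda D)\}\\
&\le(1-\lambda)\varphi(y-x)+\varphi(\lambda D).
\end{align*}
So the second defect alone satisfies the required bound.
\end{proof}

\begin{prop}\label{tails}
Assume $\diam C\le1$. For every $\xi>0$ there are an invariant set $K'$ and a function $0\le F\in L^\Phi$ such that $\psi((|z|-F)_+)\le\xi$ for all $z\in K'$.
\end{prop}

\begin{proof}
Let $\delta^*\le1$ be the supremum of $\delta(K)$ over all invariant sets $K$. If $\delta^*=0$, every invariant set contains invariant sets of arbitrarily small diameter, and Cantor's theorem gives a fixed point. So $\delta^*>0$. Fix $0<\eta<\delta^*/2$.

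\medskip

Step 1: There is an invariant set $K$ with $\delta(K)>\delta^*-\eta$ and the following property: for any $\cU,\cV\in\cA(K)$, some $z\in K$ satisfies $r_\cU(z),r_\cV(z)\le\delta^*+3\eta$.

Choose $K_0$ with $\delta(K_0)>\delta^*-\eta$. Inductively, choose $\cW_i\in\cA(K_{i-1})$ such that
$$
K_i=\{z\in K_{i-1}:r_{\cW_i}(z)\le\delta^*+\eta\}
$$
is nonempty. Let $\cW=\lim_i\cW_i$. Every $K_i$ belongs to $\cW$, so $d(\cW_i,\cW)\le\delta^*+\eta$. By the symmetry of $d$,
$$
d(\cW,\cW)=\lim_id(\cW,\cW_i)=\lim_id(\cW_i,\cW)\le\delta^*+\eta .
$$
Thus $K=\{z\in K_0:r_\cW(z)\le\delta^*+2\eta\}$ belongs to $\cW$. It is invariant, and $\delta(K)\ge\delta(K_0)$. For $\cU\in\cA(K)$ we have $\lim_{z\to\cW}r_\cU(z)=d(\cW,\cU)\le\delta^*+2\eta$. Hence the set $\{z\in K:r_\cU(z)\le\delta^*+3\eta\}$ belongs to $\cW$. Any two such sets therefore intersect.

\medskip

Step 2: Choice of $K'$ and $F$. Put $\delta=\delta(K)$. Choose $\cU_j\in\cA(K)$ such that $\{z\in K:r_{\cU_j}(z)\le\delta+1/j\}$ is nonempty. This set is invariant, so it belongs to some $\cV_j\in\cA(K)$. Then $d(\cU_j,\cV_j)\le\delta+1/j$. Put $\cU=\lim_j\cU_j$, $\cV=\lim_j\cV_j$ and
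$$
K'=\{z\in K:r_\cU(z)\le\delta^*+3\eta,\ r_\cV(z)\le\delta^*+3\eta\}.
$$
By Step 1, $K'$ is an invariant set.

Write $\Lim=\lim_j\lim_{y\to\cV_j}\lim_{x\to\cU_j}$ and $m=\max\{|x|,|y|\}$. The weak limits $G_k=\Lim\min\{m,ke\}$ increase with $k$ and are bounded in norm. So $G=\sup_kG_k$ belongs to $L^\Phi$. Put $F=2G+e$, and let $b=\Lim\chi_{\{m>F\}}$ in the weak$^*$ topology of $L^\infty$. Since $\min\{F,ke\}\chi_{\{m>F\}}\le\min\{m,ke\}$, we have $\min\{F,ke\}\,b\le G$ for every $k$. Consequently
\begin{equation}\label{median}
b\le1/2\quad\text{a.e.}
\end{equation}

\medskip

Step 3: The estimate. Fix $z\in K'$ and $0<\lambda\le1/4$. Apply Lemma \ref{defect} to $\cU_j$, $\cV_j$ and $z$, after a dilation by $1/\delta$, with $R=2/\delta^*$. Since $\lim_jr_{\cU_j}(z)/\delta\le1+8\eta/\delta^*$, we obtain
$$
\Lim\Delta_\lambda\Big(\frac{x-y}\delta,\frac{x-z}\delta\Big)\le M'\lambda\eta,
$$
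where $M'$ depends only on $\delta^*$ and on the space. Now exchange the roles of $\cU_j$ and $\cV_j$, and use Lemma \ref{stable} to restore the order of the limits in each term of the defect. This gives
$$
\Lim\Delta_\lambda\Big(\frac{y-x}\delta,\frac{y-z}\delta\Big)\le M'\lambda\eta .
$$
For $u\ge0$ put
$$
g_\lambda(t,u)=\tP(t,u)-\frac{\tP(t,\lambda u)}\lambda=\int_0^u\big(\tP'(t,v)-\tP'(t,\lambda v)\big)\,dv .
$$
This function is nonnegative and nondecreasing in $u$, and it increases to $\Psi(t,u)$ as $\lambda\downarrow0$. Let $D(t)$ be the distance from $z(t)$ to the segment joining $x(t)$ and $y(t)$. The contribution of $q$ to the defects is nonnegative, so Lemma \ref{scalar} yields
$$
\Lim\int_\Omega g_\lambda(t,D/\delta)\,d\mu\le2M'\eta .
$$
We have $\delta\le1$, and $D\ge(|z|-F)_+$ on $\{m\le F\}$. Hence \eqref{median} gives
$$
\frac12\int_\Omega g_\lambda(t,(|z|-F)_+)\,d\mu\le\int_\Omega(1-b)\,g_\lambda(t,(|z|-F)_+)\,d\mu\le2M'\eta .
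$$
Letting $\lambda\downarrow0$, we get $\psi((|z|-F)_+)\le4M'\eta$. It remains to take $\eta$ small.
\end{proof}

The goal of this section is the following result.

\begin{theorem}\label{reduce}
Assume that $C$ is weakly compact or that $X$ contains no singular sequence. Then $C$ contains an equi-integrable invariant set.
\end{theorem}

\begin{proof}
It suffices to prove that $C$ contains invariant sets $K$ with $\omega(K)$ arbitrarily small. Indeed, the hypothesis passes to invariant subsets, so we then obtain a decreasing sequence $(K_j)$ with $\omega(K_j)\to0$. Any sequence $z_j\in K_j$ is equi-integrable, and so it has a weak cluster point. Thus $\bigcap_jK_j$ is nonempty, and it is the required set.

After a translation and a dilation we may assume $\|z\|\le1/2$ on $C$. Suppose that there is $\eps>0$ with $\omega(K)>\eps$ for all invariant $K$. Take $\gamma$ from \eqref{OC} for $\eps/2$. Let $0<\xi<\gamma/2$, and take $K'$ and $F$ from Proposition \ref{tails}.

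Choose $z_n\in K'$ and sets $D_n$ with $P(D_n)\to0$ and $\|z_n\chi_{D_n}\|>\eps$. Pass to a subsequence $z_n=g_n+h_n$ as in Lemma \ref{split}. Since $\|g_n\chi_{D_n}\|\to0$, we have $\|h_n\|>\eps/2$ for large $n$. Also $P(E_n)\to0$, so $h_n$ eventually vanishes on $A$. By \eqref{OC} and \eqref{dec},
$$
N(h_n)+\psi(h_n)=\rho(h_n)>\gamma\quad\text{for large }n.
$$
On the other hand, $|h_n|\le(|z_n|-F)_++F\chi_{E_n}$, and therefore $\limsup_n\psi(h_n)\le\xi$. Passing to a further subsequence, we may assume that $N(h_n)\to\nu\ge\gamma/2$ and that $(g_n)$ converges weakly.

If $C$ is weakly compact, then $\alpha C$ is weakly compact in $L^1(\mu)$, hence uniformly integrable. This forces $\nu=0$, a contradiction.

In the other case, fix $k\in\mathbb N$. Apply Mazur's theorem to the weakly null sequence $(g_{2n}-g_{2n-1})/2$, and average at least $1/\nu$ successive convex blocks. We obtain a finitely supported sequence of scalars $(c_n)_{n\ge k}$ with
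$$
\sum_n|c_n|=1,\qquad\max_n|c_n|\le\nu,\qquad\Big\|\sum_nc_ng_n\Big\|\le\frac1k .
$$
Put $f_k=\nu^{-1}\sum_nc_nz_n\in X$ and $H_k=\nu^{-1}\sum_nc_nh_n$. Then $\|f_k-H_k\|\to0$ and $P(\supp H_k)\to0$. The $h_n$ are disjoint and $|c_n|/\nu\le1$. Hence
$$
N(H_k)\to1,\qquad\|H_k\|_\at\le\frac12,\qquad\limsup_k\psi(H_k)\le\frac\xi\nu\le\frac{2\xi}\gamma .
$$
By \eqref{dec}, $\limsup_k\rho(H_k)\le1+2\xi/\gamma$. Thus $f_k\to0$ in measure, $N(f_k)\to1$ and $\limsup_k\|f_k\|\le1+2\xi/\gamma$. The number $\gamma$ does not depend on $\xi$. Letting $\xi\to0$, diagonalizing and normalizing, we obtain a singular sequence in $X$. This is again a contradiction.
\end{proof}

\section{Weak fixed point property in Musielak--Orlicz spaces}\label{sec4}

Let $T$ be as in the previous section, and assume that it has an equi-integrable invariant set. This set is weakly compact, so it contains a minimal invariant set $K$. After a dilation, $\diam K=1$. We recall that $K$ is separable and that, by the Goebel--Karlovitz lemma \cite{GK}, $\|w_n-z\|\to1$ for every a.f.p.s.\ $(w_n)$ in $K$ and every $z\in K$.

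Fix an a.f.p.s.\ $(x_n)$ in $K$ which converges weakly to some $\bar x\in K$. It converges on each atom, so equi-integrability gives
\begin{equation}\label{atconv}
\|(x_n-\bar x)\chi_{\Omega\setminus\Omega_c}\|\to0 .
\end{equation}
Put $K^0=\{z\in K:\|z-\bar x\|_\at\le1/3\}$. We may assume that $x_n\in K^0$ for all $n$. Let $Z$ be a countable dense subset of $K^0$, and put
$$
U=\inf_{u\in Z}u,\qquad V=\sup_{u\in Z}u,\qquad W=V-U,\qquad S=\{\alpha>0\}.
$$
The functions $U$, $V$ and $W$ may take infinite values. Every $z\in K^0$ satisfies $U\le z\le V$ a.e.

\begin{lem}\label{two}
Let $(w_n)$ be an a.f.p.s.\ in $K^0$. Then $N(w_n-z)+q(w_n-z)\to1$ for every $z\in K^0$, and $\dist(w_n,\{U,V\})\to0$ in measure on $S$.
\end{lem}

\begin{proof}
Let $z\in K^0$. Then $\tr(w_n-z)\le1$ and $\|w_n-z\|_\at\le2/3$. For $1<r<9/8$ and large $n$, \eqref{dec} gives $\tr(r(w_n-z))=\rho(r(w_n-z))>1$. Since $\tr$ is Lipschitz on bounded sets, $\tr(w_n-z)\to1$.

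It follows that, for $u,v\in Z$, the nonnegative functions
$$
\tP(t,w_n-u)+\tP(t,w_n-v)-2\tP\Big(t,w_n-\frac{u+v}2\Big)
$$
tend to zero in $L^1(\mu)$. It is enough to prove the lemma for a subsequence of any given subsequence. So we may assume that these functions tend to zero a.e., for all $u,v\in Z$.

For almost every $t$ we can then argue as follows. Let $s$ be a finite accumulation point of $(w_n(t))$. The convex function $r\mapsto\tP(t,s-r)$ is affine between $u(t)$ and $v(t)$ for all $u,v\in Z$. Hence it is affine on the interval $I=[U(t),V(t)]\cap\mathbb R$, which contains $s$. It vanishes at $s$, where its one-sided derivatives are $\pm\alpha(t)$. So it equals $\alpha(t)|s-r|$ on $I$. In particular $\Psi(t,s-z(t))=0$. Moreover, if $\alpha(t)>0$, then $s$ is an endpoint of $I$.

Therefore, for each $k$, the functions $\Psi(t,w_n-z)$ and $\chi_S\dist(w_n,\{U,V\})$ tend to zero a.e.\ after restriction to $\{|w_n|\le ke\}$. As $(w_n)$ is bounded in measure, both tend to zero in measure. Finally, $\int_E\Psi(t,w_n-z)\,d\mu\le\|(w_n-z)\chi_E\|$ for every $E$. Vitali's theorem gives $\psi(w_n-z)\to0$, and the first assertion follows from \eqref{dec}.
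\end{proof}

Write $N_c(f)=N(f\chi_{\Omega_c})$.

\begin{lem}\label{chain}
For each $k\in\mathbb N$ there are sequences $(w^i_n)_n$ in $K$, $0\le i\le k$, with the following properties. For $1\le i\le k$ put
$$
f^i_n=4k(w^i_n-w^{i-1}_n),\qquad B^i_n=\{t\in S:|f^i_n(t)|\ge2kW(t)>0\}.
$$
Then, as $n\to\infty$:
\begin{itemize}
\item[$a)$] $\|f^i_n\|\to1$, $N(f^i_n)\to1$ and $\psi(f^i_n)\to0$;
\item[$b)$] $f^i_n\chi_{S\setminus B^i_n}\to0$ in measure;
\item[$c)$] $N_c(w^k_n-w^0_n)\to1/4$.
\end{itemize}
\end{lem}

\begin{proof}
Apply Lemma \ref{two} to $(x_m)_m$ with $z=x_n$, and use \eqref{atconv}. We find $y_n=x_{m(n)}$, with $m(n)\ge n$, such that $N_c(x_n-y_n)\to1$. Put $w^0_n=x_n$. Repeated use of Lemma \ref{between} gives approximate fixed point sequences $(w^i_n)_n$ in $K$ with
$$
\limsup_n\|w^i_n-w^{i-1}_n\|\le\frac1{4k},\qquad\limsup_n\|w^i_n-y_n\|\le1-\frac i{4k}.
$$
Since $N_c\le N\le\|\cdot\|$ and $N_c(x_n-y_n)\to1$, the triangle inequality for $N_c$ forces $N_c(f^i_n)\to1$, as well as $c)$. Now $a)$ follows from $N+\psi\le\tr$ and $\limsup_n\tr(f^i_n)\le1$.

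We have $\limsup_n\|w^i_n-\bar x\|_\at\le1/4$, so $w^i_n\in K^0$ for large $n$. By Lemma \ref{two}, the distance from $|w^i_n-w^{i-1}_n|$ to $\{0,W\}$ tends to zero in measure on $S$. This gives $b)$.
\end{proof}

In the main theorem of this section, order continuity is not assumed.

\begin{theorem}\label{weak}
For an arbitrary Musielak--Orlicz space $L^\Phi$, the following conditions are equivalent:
\begin{itemize}
\item[1)] $L^\Phi$ has the $w$-FPP.
\item[2)] $L^\Phi$ contains no isometric copy of $L^1[0,1]$.
\item[3)] The norm is order continuous, and the set
$$\Lambda=\{t\in\Omega_c:\Phi(t,u)=\alpha(t)|u|\text{ for all }u\in\mathbb R\}$$
is null.
\end{itemize}
\end{theorem}

\begin{proof}
$1)\Rightarrow2)$ is Alspach's theorem \cite{Al}.

$2)\Rightarrow3)$. The space $\ell_\infty$ contains $L^1[0,1]$ isometrically, so the norm is order continuous by Lemma \ref{oc}. If $\mu(\Lambda)>0$, the functions supported on $\Lambda$ form a nonatomic $L^1$-space, which contains $L^1[0,1]$ isometrically.

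$3)\Rightarrow1)$. Suppose that the $w$-FPP fails. By Theorem \ref{reduce} we are in the setting of this section. Put
$$
S_k=\{t\in S\cap\Omega_c:W(t)\in\{0,\infty\}\text{ or }\Psi(t,2kW(t))>0\}.
$$
On $\Omega_c$ we have $\tP=\Phi$. Since $\Lambda$ is null, the sets $S_k$ increase to $S\cap\Omega_c$ up to a null set. By equi-integrability we can fix $k$ such that $N_c((u-v)\chi_{\Omega\setminus S_k})\le1/8$ for all $u,v\in K$.

Apply Lemma \ref{chain} with this $k$. On $B^i_n\cap S_k$ we have $\Psi(t,f^i_n)\ge\Psi(t,2kW)>0$, and the lower bound does not depend on $n$. Hence $\psi(f^i_n)\to0$ implies $P(B^i_n\cap S_k)\to0$. By $b)$, each $f^i_n$ tends to zero in measure on $S_k$, and so does $w^k_n-w^0_n$. Vitali's theorem now gives $\limsup_nN_c(w^k_n-w^0_n)\le1/8$. This contradicts $c)$.
\end{proof}

\section{Fixed point property and asymptotically isometric copies of $\ell_1$}

A Banach space contains an a.i.c.\ of $\ell_1$ if there are vectors $z_n$ in it and numbers $\eps_n\in(0,1)$, with $\eps_n\to0$, such that
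$$
\sum_n(1-\eps_n)|c_n|\le\Big\|\sum_nc_nz_n\Big\|\le\sum_n|c_n|\qquad\text{for all }(c_n)\in\ell_1 .
$$
Every such space fails the FPP \cite{DL}. Our main result is that there is no other obstruction in the present setting.

\begin{theorem}\label{main}
Let $L^\Phi$ be a Musielak--Orlicz space with order continuous norm, and let $X$ be a closed subspace. The following conditions are equivalent:
\begin{itemize}
\item[1)] $X$ has the FPP.
\item[2)] $X$ contains no asymptotically isometric copy of $\ell_1$.
\item[3)] $X$ contains no singular sequence.
\end{itemize}
\end{theorem}

\begin{proof}
$1)\Rightarrow2)$ is the result of \cite{DL} just quoted.

$2)\Rightarrow3)$. Let $(f_n)$ be a singular sequence in $X$, and apply the splitting lemma in $L^1(\mu)$ to $(\alpha f_n)$. The equi-integrable part tends to zero in measure, and hence in norm. So, along a subsequence, there are disjoint sets $E_n$ with $N(f_n\chi_{\Omega\setminus E_n})\to0$ and $N(f_n\chi_{E_n})\to1$. For $(c_n)\in\ell_1$,
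$$
\sum_n|c_n|\ge\Big\|\sum_nc_nf_n\Big\|\ge N\Big(\sum_nc_nf_n\Big)\ge\sum_n|c_n|\big(N(f_n\chi_{E_n})-N(f_n\chi_{\Omega\setminus E_n})\big).
$$
After discarding finitely many terms, $(f_n)$ spans an a.i.c.\ of $\ell_1$.

$3)\Rightarrow1)$. Suppose that $X$ fails the FPP. By Theorem \ref{reduce} we are in the setting of Section \ref{sec4}, with $K\subset X$. Put
$$
p_k=\sup\Big\{P(B):B\subset S\cap\{W>0\},\ \int_B\alpha W\,d\mu\le\frac1k\Big\}.
$$
Since $\alpha W>0$ on $S\cap\{W>0\}$, we have $p_k\to0$.

For each $k$, consider the functions $f^1_n\in X$ of Lemma \ref{chain}. For large $n$,
$$
\int_{B^1_n}\alpha W\,d\mu\le\frac{N(f^1_n)}{2k}\le\frac1k,
$$
and so $P(B^1_n)\le p_k$. By $a)$ and $b)$, for $n$ large enough the function $u_k=f^1_n/\|f^1_n\|$ satisfies
$$
N(u_k)\ge1-\frac1k,\qquad P\Big(\alpha|u_k|>\frac1k\Big)\le p_k+\frac1k .
$$
Thus $(u_k)$ is a singular sequence in $X$, contrary to 3).
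\end{proof}

\begin{cor}\label{whole}
Let $L^\Phi$ be an arbitrary Musielak--Orlicz space.
\begin{itemize}
\item[$a)$] $L^\Phi$ has the FPP if and only if it contains no a.i.c.\ of $\ell_1$.
\item[$b)$] The same equivalence holds for all closed subspaces of $L^\Phi$ if and only if the norm is order continuous.
\end{itemize}
\end{cor}

\begin{proof}
In the order continuous case, apply Theorem \ref{main}. Otherwise $L^\Phi$ contains $\ell_\infty$ isometrically, by Lemma \ref{oc}. It then contains $\ell_1$ isometrically and fails the FPP. It also contains $c_0$ isometrically, and $c_0$ fails the FPP although it contains no copy of $\ell_1$.
\end{proof}

\section{Variable Lebesgue spaces, Orlicz spaces and a renorming of $L^1$}

Let $p:\Omega\to[1,\infty]$ be measurable. As in \cite{DJ}, the space $L^{p(\cdot)}(\Omega)$ is defined by the modular
$$
\rho(f)=\int_{\{p<\infty\}}|f|^{p(t)}\,d\mu+\|f\chi_{\{p=\infty\}}\|_\infty .
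$$
Its norm is order continuous when $p$ is essentially bounded on $\{p<\infty\}$ and $\{p=\infty\}$ is essentially a finite union of atoms. In all other cases it contains $\ell_\infty$ isometrically \cite[Theorem 2.3 and the proof of Theorem 3.3]{DJ}.

\begin{cor}\label{vls}
Let $X$ be a closed subspace of a variable Lebesgue space $L^{p(\cdot)}(\Omega)$ with order continuous norm. The following conditions are equivalent:
\begin{itemize}
\item[1)] $X$ has the FPP.
\item[2)] $X$ contains no a.i.c.\ of $\ell_1$.
\item[3)] There is no normalized sequence $(f_n)$ in $X$ such that $f_n\to0$ in measure and $\|f_n\chi_{\{p>1\}}\|\to0$.
\end{itemize}
\end{cor}

\begin{proof}
Take $\Phi(t,u)=|u|^{p(t)}$ on $\{p<\infty\}$ and $A=\{p=\infty\}$. Then $\alpha=\chi_{\{p=1\}}$ and $N(f)=\|f\chi_{\{p=1\}}\|$. So a sequence as in 3) is singular. Conversely, a singular sequence satisfies $\rho(f_n\chi_{\{p>1\}})\le1-N(f_n)\to0$. As the finite values of $p$ are essentially bounded, $\|f_n\chi_{\{p>1\}}\|\to0$. After normalization the sequence is as in 3). Now apply Theorem \ref{main}.
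\end{proof}

Reflexive subspaces satisfy 2), which gives Maurey's theorem and \cite[Theorem 4.2]{DJ}. If $\{p=1\}$ is a finite union of atoms, then the whole space satisfies 3), which gives the characterization in \cite{DJL}.

For an example of a different kind, let $p=1$ on $[0,1]$ and $p(t)=t$ on $(1,2]$. Let $X$ consist of the functions $f\in L^{p(\cdot)}[0,2]$ with $f(t)=f(t+1)$ for a.e.\ $t\in[0,1]$. Restriction to $(1,2]$ is an isomorphism of $X$ onto the nonreflexive space $L^{p(\cdot)}(1,2]$, so 3) holds. Thus $X$ has the FPP, although the ambient space fails even the $w$-FPP.

\medskip

Next, let $\Phi$ be independent of $t$. For the three classical measure spaces below, order continuity is the same as separability, and it amounts to the appropriate $\Delta_2$-condition.

\begin{cor}\label{orlicz}
\begin{itemize}
\item[$a)$] The Orlicz space $L^\Phi[0,1]$ has the FPP if and only if it is separable and $\Phi$ is not a multiple of $|u|$.
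\item[$b)$] Each of the Orlicz spaces $\ell^\Phi$ and $L^\Phi[0,\infty)$ has the FPP if and only if it is separable and $\lim_{u\to0^+}\Phi(u)/u=0$.
\end{itemize}
\end{cor}

\begin{proof}
By Lemma \ref{oc} we may assume that the norm is order continuous. If $\alpha=0$, there are no singular sequences, and the FPP holds. So let $\alpha>0$.

$a)$ If $\Phi$ is a multiple of $|u|$, the space is isometric to $L^1[0,1]$. Otherwise $\Psi(u_0)>0$ for some $u_0>0$, and by convexity
$$
|u|\le\min\{|u|,u_0\}+\frac{u_0}{\Psi(u_0)}\Psi(u)\qquad(u\in\mathbb R).
$$
A singular sequence would satisfy $f_n\to0$ in measure and $\psi(f_n)\le1-N(f_n)\to0$. The inequality would then give $\int_0^1|f_n|\to0$, which is incompatible with $N(f_n)\to1$.

$b)$ Take disjoint sets $I_n$ of measure $n$, and put $f_n=\chi_{I_n}/(\alpha n)$. Then $N(f_n)=1$ and $\rho(f_n)=n\Phi(1/(\alpha n))\to1$. So $(f_n/\|f_n\|)$ is singular.
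\end{proof}

For instance, $\Phi(u)=|u|\log(1+|u|)$ gives the FPP for $L\log L$ on $[0,1]$. A function equal to $|u|/\log(1/|u|)$ near zero gives a nonreflexive space with a $1$-symmetric basis and the FPP. We finish with an analogue of Lin's renorming for $L^1$.

\begin{cor}\label{L1}
Let $\mu$ be a $\sigma$-finite measure, $P$ an equivalent probability and $\eps>0$. The norm
$$
|||f|||=\sup_{E\in\Sigma}\frac1{1+\eps P(E)}\int_E|f|\,d\mu
$$
satisfies $(1+\eps)^{-1}\|f\|_1\le|||f|||\le\|f\|_1$, and $(L^1(\mu),|||\cdot|||)$ has the FPP. In particular, $L^1[0,1]$ has rearrangement invariant norms with the FPP arbitrarily close to its usual norm.
\end{cor}

\begin{proof}
The inequalities are clear. Let $\Phi(t,u)=\big(|u|-\eps\frac{dP}{d\mu}(t)\big)_+$. Then
$$
\rho(f)=\sup_{E\in\Sigma}\Big(\int_E|f|\,d\mu-\eps P(E)\Big),
$$
so $|||\cdot|||$ is the Luxemburg norm of $L^\Phi$. It is order continuous and $\alpha=0$. Hence Theorem \ref{main} applies.
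\end{proof}

Theorem \ref{weak}, unlike Theorem \ref{main}, concerns only the whole space. We do not know whether a closed subspace of an order continuous $L^\Phi$, or even of $L^1[0,1]$, must have the $w$-FPP when it contains no isometric copy of $L^1[0,1]$.

\begin{thebibliography}{99}

\bibitem{AK} F. Albiac, N. J. Kalton, {\it Topics in Banach Space Theory}, Springer, 2006.

\bibitem{Al} D. E. Alspach, {\it A fixed point free nonexpansive map}, Proc. Amer. Math. Soc. 82 (1981), 423--424.

\bibitem{nic} F. E. Castillo-S\'antos, P. N. Dowling, H. Fetter, M. Jap\'on, C. J. Lennard, B. Sims, B. Turett, {\it Near-infinity concentrated norms and the fixed point property for nonexpansive maps on closed, bounded, convex sets}, J. Funct. Anal. 275 (2018), 559--576.

\bibitem{DJ} T. Dom\'{\i}nguez Benavides, M. A. Jap\'on, {\it Fixed point properties and reflexivity in variable Lebesgue spaces}, J. Funct. Anal. 280 (2021); arXiv:2010.02817.

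\bibitem{DJL} T. Dom\'{\i}nguez Benavides, M. Jap\'on, P. K. Lin, {\it Projection schemes and the fixed point property in nonreflexive Banach spaces}, arXiv:2610.10928.

\bibitem{DL} P. N. Dowling, C. J. Lennard, {\it Every nonreflexive subspace of $L_1[0,1]$ fails the fixed point property}, Proc. Amer. Math. Soc. 125 (1997), 443--446.

\bibitem{DLT} P. N. Dowling, C. J. Lennard, B. Turett, {\it Reflexivity and the fixed-point property for nonexpansive maps}, J. Math. Anal. Appl. 200 (1996), 653--662.

\bibitem{c0} {\it Every Banach space isomorphic to $c_0$ has the weak fixed point property}, preprint, arXiv:2612.09234.

\bibitem{Ga} D. J. H. Garling, {\it Stable Banach spaces, random measures and Orlicz function spaces}, in: Probability Measures on Groups, Lecture Notes in Math. 928, Springer, 1982, 121--175.

\bibitem{GK} K. Goebel, W. A. Kirk, {\it Topics in Metric Fixed Point Theory}, Cambridge University Press, 1990.

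\bibitem{HJ} C. A. Hern\'andez Linares, M. A. Jap\'on, {\it A renorming in some Banach spaces with applications to fixed point theory}, J. Funct. Anal. 258 (2010), 3452--3468.

\bibitem{Hu} H. Hudzik, {\it Banach lattices with order isometric copies of $l^\infty$}, Indag. Math. 9 (1998), 521--527.

\bibitem{KM} J.-L. Krivine, B. Maurey, {\it Espaces de Banach stables}, Israel J. Math. 39 (1981), 273--295.

\bibitem{Lin} P. K. Lin, {\it There is an equivalent norm on $\ell_1$ that has the fixed point property}, Nonlinear Anal. 68 (2008), 2303--2308.

\bibitem{Ma} B. Maurey, {\it Points fixes des contractions de certains faiblement compacts de $L^1$}, S\'eminaire d'Analyse Fonctionnelle 1980--81, Expos\'e VIII, \'Ecole Polytechnique, Palaiseau.

\bibitem{MN} P. Meyer-Nieberg, {\it Banach Lattices}, Springer, 1991.

\bibitem{Mu} J. Musielak, {\it Orlicz Spaces and Modular Spaces}, Lecture Notes in Math. 1034, Springer, 1983.

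\bibitem{OA} OpenAI, {\it Fixed points of nonexpansive maps in reflexive Banach spaces}, preprint, September 2026, github.com/openai/math.

\bibitem{TC} H. B. Thompson, Y. Cui, {\it The fixed point property in Musielak--Orlicz sequence spaces}, Comment. Math. Univ. Carolin. 42 (2001), 299--309.

\end{thebibliography}

\end{document}
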